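# Gorenstein local rings of countable Cohen–Macaulay type are hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the folklore conjecture that a Gorenstein local ring with uncountable residue field and countable Cohen–Macaulay type is a hypersurface. More precisely, every Gorenstein local ring with infinite residue field that is not a hypersurface has strongly unbounded Cohen–Macaulay type. In the proof we show that a family of intervals of subfunctors is nontrivial, and deduce the existence of the indecomposable modules that open them.

## 1. Introduction

Throughout, $(R,\mathfrak m,k)$ is a commutative noetherian local ring of dimension $d$. It is a *hypersurface* if $\operatorname{edim}R-\operatorname{depth}R\le1$. It has *finite* (*countable*) *CM type* if it has finitely (at most countably) many indecomposable maximal Cohen–Macaulay (MCM) modules up to isomorphism. It has *strongly unbounded CM type* if, for infinitely many $n$, it has infinitely many indecomposable MCM modules of multiplicity $n$.

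Herzog [H] proved in 1978 that Gorenstein rings of finite CM type are hypersurfaces. Buchweitz, Greuel and Schreyer [BGS] classified the hypersurfaces of countable type. The missing link is the following folklore conjecture, recorded in [St, Conjecture 1.1] and [KLT, §3], where it is tentatively dated to the 1980s.

> **Conjecture.** A Gorenstein local ring of countable CM type is a hypersurface.

An uncountability hypothesis is needed, since a countable ring such as $\mathbb Q[x,y]/(x^2,y^2)$ trivially has countable type. As usual, we take $k$ to be uncountable.

### Previous results

- The conjecture is known for complete intersections with uncountable algebraically closed residue field, by Avramov and Iyengar [AI]; see [KLT, §3].
- The case $d=0$ is classical. For $d=1$, Karr–Wiegand and Leuschke–Wiegand constructed the required families when $R$ is analytically unramified or contains a field; see [LW, §2].
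- For standard graded rings, Stone [St] proved the one-dimensional case and restricted the $h$-vector in general. Faenzi and Pons-Llopis [FP] determined the graded representation type of reduced arithmetically Cohen–Macaulay projective schemes.
- Dieterich [D] and Popescu–Roczen [PR] proved the second Brauer–Thrall theorem for complete isolated hypersurface singularities over an algebraically closed field: infinite type implies strongly unbounded type.

Normal surfaces over an algebraically closed field can also be approached through divisor class groups and Auslander–Reiten theory, and we claim no novelty for them.

### New results

**Theorem A.** *Let $R$ be a Gorenstein local ring with infinite residue field $k$, and suppose that $R$ is not a hypersurface. There is a constant $c$ with the following property. For every $n\ge1$ there are $|k|$ pairwise non-isomorphic indecomposable MCM modules of one and the same multiplicity, lying between $n/c$ and $cn$. They can be chosen locally free on the punctured spectrum.*

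There is no restriction on dimension or characteristic. The ring need not be complete, reduced, graded or an isolated singularity, and it need not contain a field.

**Corollary B.** *A Gorenstein local ring with uncountable residue field and countable CM type is a hypersurface.*

**Corollary C.** *Let $R$ be a complete Gorenstein local ring with an algebraically closed coefficient field $k$. In (2) and (3), assume that $k$ is uncountable and $\operatorname{char}k\ne2$.*

1. *If $R$ is an isolated singularity, its CM type is finite or strongly unbounded.*
2. *$R$ has countably infinite CM type if and only if $R\cong k[[x_0,\dots,x_d]]/(w)$ with $d\ge1$, where $w$ is $x_1^2+\dots+x_d^2$ $(A_\infty)$ or $x_0x_1^2+x_2^2+\dots+x_d^2$ $(D_\infty)$. In particular, if $R$ is an isolated singularity of countable type, it has finite type.*
3. *The category of finitely presented functors on the stable category of MCM modules does not have Krull–Gabriel dimension $1$.*

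*Proof.* For (1), combine Theorem A with [D, PR]. For hypersurfaces, (2) is [BGS, Theorem B], and Corollary B reduces us to that case. Hiramatsu and Yoshino [HY, §1] show that Krull–Gabriel dimension $1$ would force $R$ to be an isolated singularity of countably infinite type. So (2) gives (3). ∎

Part (2) answers the question of Huneke and Leuschke [HL], whether isolated singularities of countable type have finite type, for these Gorenstein rings. We do not settle the non-Gorenstein case.

### The method

The intervals of Section 3 resemble those of Puninski [P], who describes intervals in the lattice of finitely generated subfunctors of a representable functor by pointed MCM modules, their *free realizations*. He computes these intervals from a known list of indecomposables and reads off the modules that open them.

We have no such list. But nontriviality of an interval can be tested on a free realization alone, and in the one-parameter families below a given module opens only finitely many intervals. Section 3 turns this into a criterion for strongly unbounded type. Section 4 verifies the criterion for $d\ne2$ by a dimension count. For $d=2$, duality makes that count vacuous, and Sections 5 and 6 replace it by a parity argument.

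## 2. Preliminaries

From now on $R$ is Gorenstein and not regular, and $k$ is infinite. Write $e(X)$ for multiplicity, $\mu(X)$ for the minimal number of generators, and $D$ for Matlis duality.

Let $\mathcal T$ be the stable category of MCM modules, with morphism spaces $\mathcal T(X,Y)$. It is triangulated, with $[1]=\Omega^{-1}$ and $\mathcal T(X,Y[1])=\operatorname{Ext}^1_R(X,Y)$. We use three standard facts from [Bu, Chapters 4, 6, 7].

**(F1)** There is an exact functor $D^b(\operatorname{mod}R)\to\mathcal T$ extending the projection of MCM modules. Let $K$ be the image of $k$. Then $\mathcal T(X,K)=\underline{\operatorname{Hom}}_R(X,k)$ for MCM modules $X$. The algebra map $\operatorname{Ext}^*_R(k,k)\to\bigoplus_n\mathcal T(K,K[n])$ is bijective in degrees $n>d$.

**(F2)** (Auslander–Reiten duality.) If $X$ is locally free on the punctured spectrum, then $\mathcal T(X,Y)$ has finite length, and $D\mathcal T(X,Y)\cong\mathcal T(Y,X[d-1])$ naturally in both variables.

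**(F3)** Let $P_Y$ be a complete resolution of $Y\in\mathcal T$ by finitely generated free modules. For an arbitrary $R$-module $M$, put $\widehat H^i(Y,M)=H^i\operatorname{Hom}_R(P_Y,M)$. This is an $R$-linear functor of $Y\in\mathcal T$, has long exact sequences in $M$, and equals $\mathcal T(Y,M[i])$ when $M$ is MCM.

Let $\mathcal K$ be the class of finite direct sums of shifts of $K$. Its objects are locally free on the punctured spectrum, and $\mathfrak m$ kills their identity morphisms in $\mathcal T$. Thus $\widehat H^i(Y,M)$ is a $k$-vector space for $Y\in\mathcal K$.

Put $b_n=\dim_k\mathcal T(K,K[n])$. For $n>d$ this is the $n$th Betti number of $k$, and (F2) gives
$$b_n=b_{d-1-n}\qquad(n\in\mathbb Z).\tag{1}$$

**Lemma 2.1.** *For $B\in\mathcal K$ there is a constant $c_B$ such that $\dim_k\mathcal T(B,X)\le c_B\,e(X)$ for all MCM modules $X$.*

*Proof.* We may assume $B=K[i]$. By (F1) and (F2), $\dim\mathcal T(K[i],X)\le\mu(X')\le e(X')$ for any MCM module $X'$ representing $X[1-d-i]$.

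Now $e(\Omega X)\le e(R)\mu(X)\le e(R)e(X)$. Also $X[1]$ is represented by $(\Omega(X^*))^*$, and the $R$-dual preserves multiplicity. So each shift multiplies multiplicity by at most $e(R)$. ∎

## 3. From intervals to families of modules

Let $A,B\in\mathcal K$ and $f,u\in\mathcal T(A,B)$. Define subfunctors $\psi\subseteq\varphi$ of $\mathcal T(A,-)$ by
$$\psi(X)=\mathcal T(B,X)f,\qquad \varphi(X)=\psi(X)+\{vu: v\in\mathcal T(B,X),\ vf=0\}.$$
We say that $X$ *opens the interval of $(f,u)$* if $\varphi(X)\ne\psi(X)$.

Choose a triangle
$$A\xrightarrow{f}B\xrightarrow{g}C_f\xrightarrow{h}A[1]$$
and put
$$\kappa_f(u)=g\circ u\circ h[-1]\in\mathcal T(C_f[-1],C_f).$$
In the language of [P], the pointed objects $(B,f)$ and $(B\oplus C_f,(f,gu))$ are free realizations of $\psi$ and $\varphi$.

**Lemma 3.1.** *The following are equivalent: (a) some object opens the interval of $(f,u)$; (b) $C_f$ opens it; (c) $\kappa_f(u)\ne0$.*

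*Proof.* We have $vf=0$ if and only if $v$ factors through $g$. Hence, if $gu\in\psi(C_f)$, no object opens the interval. Otherwise $C_f$ opens it, because $gu\in\varphi(C_f)$.

By exactness of $\mathcal T(B,C_f)\to\mathcal T(A,C_f)\to\mathcal T(C_f[-1],C_f)$, the condition $gu\in\psi(C_f)$ is equivalent to $\kappa_f(u)=0$. ∎

Call a $k$-subspace $V\subseteq\mathcal T(A,B)$, with $A,B\in\mathcal K$, **mobile** if the set of $f\in V$ with $\kappa_f|_V\ne0$ is Zariski dense in $V$.

**Proposition 3.2.** *If a mobile subspace exists, the conclusion of Theorem A holds.*

*Proof.* Let $u_1,\dots,u_N$ be a basis of a mobile subspace $V\subseteq\mathcal T(A,B)$. Write $f_a=\sum a_ju_j$ for $a\in k^N$. Since $k^N$ is irreducible, we may renumber so that
$$W=\{a\in k^N:\kappa_{f_a}(u_1)\ne0\}$$
is dense.

*Step 1: the universal extension.* Let $A'$ be a module representing $A[1]$, so that $\mathcal T(A,B)=\operatorname{Ext}^1_R(A',B)$. Over $S=R[t_1,\dots,t_N]$, form the extension
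$$0\to B\otimes_RS\to\mathcal C\to A'\otimes_RS\to0$$
with class $\sum t_ju_j$. For $a\in k^N$ choose lifts $\tilde a_j\in R$. For $n\ge1$ set
$$z_1=(t_1-\tilde a_1)^n,\qquad z_j=t_j-\tilde a_j\ \ (j\ge2),\qquad C_{a,n}=\mathcal C/(z)\mathcal C.$$

The sequence $z$ is regular on both end terms, hence on $\mathcal C$, and $C_{a,n}$ is an extension of $(A')^n$ by $B^n$. It is therefore MCM, locally free on the punctured spectrum, and of multiplicity $n(e(A')+e(B))$. Moreover $C_{a,1}\cong C_{f_a}$ in $\mathcal T$.

*Step 2: base change.* For $Y\in\{A,B\}$, the module $\widehat H^i(Y,\mathcal C)$ is finitely generated over $S/\mathfrak mS=k[t]$. Choose $0\ne\delta\in k[t]$ such that these modules, for $0\le i\le N$, become free over $O=k[t][1/\delta]$. Put
$$P=\widehat H^0(B,\mathcal C)_\delta,\qquad P'=\widehat H^0(A,\mathcal C)_\delta.$$
Each $u_j$ induces an $O$-linear map $F_j:P\to P'$.

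We claim that, if $\delta(a)\ne0$, then
$$\mathcal T(B,C_{a,n})\cong P/(z)P,\qquad \mathcal T(A,C_{a,n})\cong P'/(z)P',\tag{2}$$
with precomposition by $u_j$ corresponding to $F_j$.

Put $\mathcal C_j=\mathcal C/(z_1,\dots,z_j)\mathcal C$. By induction on $j$, the natural map
$$\widehat H^i(Y,\mathcal C)_\delta/(z_1,\dots,z_j)\longrightarrow\widehat H^i(Y,\mathcal C_j)_\delta$$
is bijective for $0\le i\le N-j$. Indeed, use the long exact sequence of $0\to\mathcal C_{j-1}\xrightarrow{z_j}\mathcal C_{j-1}\to\mathcal C_j\to0$. The induction hypothesis and freeness show that $z_j$ is injective on $\widehat H^{i+1}(Y,\mathcal C_{j-1})_\delta$, which gives the inductive step. For $j=N$ the localization is unnecessary, since $\delta$ is a unit in $k[t]/(z)$. This proves (2).

*Step 3: a generic direct summand.* For linear maps $F,G$ between finite-dimensional vector spaces,
$$G(\ker F)\not\subseteq\operatorname{im}F\iff\operatorname{rank}\begin{pmatrix}F&0\\G&F\end{pmatrix}>2\operatorname{rank}F.$$
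Take $F=\sum t_jF_j$ and $G=F_1$. By Lemma 3.1 and (2), the condition holds at every $a\in W$ with $\delta(a)\ne0$. These points are dense, so it holds over $k(t)$.

After replacing $\delta$ by a nonzero multiple, we obtain $v\in P$ and a linear form $w:P'\to O$ with
$$Fv=0,\qquad wF=0,\qquad wF_1v=1.$$
Both $F$ and $F_1$ respect the decompositions
$$P=Ov\oplus\ker(wF_1),\qquad P'=OF_1v\oplus\ker w.$$
On the first summands, $F$ acts as $0$ and $F_1$ as $1$.

*Step 4: Jordan blocks.* Fix $a_2,\dots,a_N$ such that $\delta(t_1,a_2,\dots,a_N)$ is a nonzero polynomial. Put $f=\sum_{j\ge2}a_ju_j$. To an MCM module $X$ attach the Kronecker module
$$\Phi(X)=\bigl(\mathcal T(B,X)\rightrightarrows\mathcal T(A,X)\bigr),$$
whose maps are precomposition by $f$ and by $u_1$. The functor $\Phi$ is additive.

Let $a=(\lambda,a_2,\dots,a_N)$ with $\delta(a)\ne0$; this excludes finitely many $\lambda$. Then $O/(z)=k[t_1]/(t_1-\lambda)^n$, and under (2) the map $f$ acts as $F-t_1F_1$. By Step 3, $\Phi(C_{a,n})$ has a direct summand $J_{\lambda,n}$ consisting of two copies of $k[t_1]/(t_1-\lambda)^n$, with the maps $-t_1$ and $1$. The Kronecker modules $J_{\lambda,n}$ are indecomposable and pairwise non-isomorphic.

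Write $C_{a,n}$ as a finite direct sum of indecomposable $R$-modules. By Krull–Schmidt for Kronecker modules, there is one of them, say $X_{\lambda,n}$, such that $J_{\lambda,n}$ is a summand of $\Phi(X_{\lambda,n})$. Lemma 2.1 and Step 1 give
$$n/c_B\le e(X_{\lambda,n})\le n\bigl(e(A')+e(B)\bigr).$$

Each $\Phi(X)$ has only finitely many indecomposable summands up to isomorphism. So, for fixed $n$, the modules $X_{\lambda,n}$ form $|k|$ isomorphism classes. Only finitely many multiplicities occur, so one of them occurs $|k|$ times. ∎

It remains to find a mobile subspace whenever $R$ is not a hypersurface.

## 4. Dimension different from two

The next lemma is a triangulated version of Tits' dimension count.

**Lemma 4.1.** *Let $A,B\in\mathcal K$. If $\kappa_f$ vanishes on $\mathcal T(A,B)$ for some $f$, then*
$$\dim\mathcal T(A,B)\le\dim\mathcal T(A,A)+\dim\mathcal T(B,B)+\dim\mathcal T(B,A[1]).$$

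*Proof.* The map $u\mapsto gu$ has kernel $f\,\mathcal T(A,A)$. By the proof of Lemma 3.1, its image lies in $\mathcal T(B,C_f)f$. Finally, the sequence $\mathcal T(B,B)\to\mathcal T(B,C_f)\to\mathcal T(B,A[1])$ is exact. ∎

**Proposition 4.2.** *If $d\ne2$ and $R$ is not a complete intersection, then $\mathcal T(K,K[n])$ is mobile for some $n\in\mathbb Z$.*

*Proof.* Otherwise Lemma 4.1 applies to $A=K$, $B=K[n]$ for every $n$, and gives $b_n\le2b_0+b_{1-n}$. Apply this to both $n$ and $1-n$. By (1),
$$|b_n-b_{n+d-2}|\le2b_0\qquad(n\in\mathbb Z).$$
Since $d\ne2$, the Betti numbers of $k$ grow at most linearly. Gulliksen's theorem [G] says that a local ring whose residue field has polynomially bounded Betti numbers is a complete intersection. This is a contradiction. ∎

For complete intersections we use cones of cohomology operators, as in [AI].

**Proposition 4.3.** *If $R$ is a complete intersection of codimension $r\ge2$, then $\mathcal T(K,K[2])$ contains a mobile subspace.*

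*Proof.* The algebra $\mathcal E=\operatorname{Ext}^*_R(k,k)$ is a free module over a central polynomial subalgebra $k[\chi_1,\dots,\chi_r]$, with $\deg\chi_i=2$; see [Sj] and [Av, §10.2]. Let $V$ be the image of $k\chi_1+k\chi_2$ in $\mathcal T(K,K[2])$.

Let $f,u$ be any basis of $k\chi_1+k\chi_2$. Then $f$ acts injectively on $\mathcal E$, and $u$ acts injectively on $\mathcal E/f\mathcal E$. In particular, $\mathcal E/f\mathcal E$ is nonzero in every even nonnegative degree. For $j>d$, (F1) and the triangle of $f$ give
$$\mathcal T(K,C_f[j])\cong(\mathcal E/f\mathcal E)^{j+2},$$
compatibly with right multiplication by $f$ and $u$.

Take $j>d$ even and $X=C_f[j+2]$. On the nonzero space $\mathcal T(K[2],X)$, precomposition by $f$ is zero and precomposition by $u$ is injective. So $X$ opens the interval of $(f,u)$, and $\kappa_f(u)\ne0$ by Lemma 3.1. Thus $V\ne0$, and $\kappa_f|_V\ne0$ for every nonzero $f\in V$. ∎

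## 5. A parity lemma in dimension two

Assume $d=2$. Let $U$ be the punctured spectrum, and call an MCM module a *bundle* if it is locally free on $U$. A bundle $M$ satisfies $M=\Gamma(U,M)$.

If $M,M'$ are bundles, so is $\operatorname{Hom}(M,M')$. Traces on $U$ define $\operatorname{tr}:\operatorname{End}(M)\to R$, and the trace pairing identifies $\operatorname{Hom}(M',M)$ with $\operatorname{Hom}(M,M')^*$.

Fix a system of parameters $x,y$, and put
$$\mathsf H(M,M')=H^2_{\mathfrak m}(\operatorname{Hom}(M,M'))=\frac{\operatorname{Hom}(M,M')_{xy}}{\operatorname{Hom}(M,M')_x+\operatorname{Hom}(M,M')_y}.$$
The module $I=R_{xy}/(R_x+R_y)$ is the injective hull of $k$. By local duality, the pairing $\langle\gamma,u\rangle=\operatorname{tr}(\gamma u)\in I$ gives
$$\mathsf H(M,M')\cong D\operatorname{Hom}(M',M).\tag{3}$$

An extension of bundles $0\to M'\xrightarrow{i}C\to M\to0$ has sections $s_x,s_y$ over $R_x,R_y$. Write $s_x-s_y=i\varepsilon$. Taking the class of $\varepsilon$ defines a natural $R$-linear map $\operatorname{Ext}^1_R(M,M')\to\mathsf H(M,M')$. It is injective, because a splitting over $U$ gives a splitting on global sections. We regard it as an inclusion, and write pushouts and pullbacks as products.

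The following lemma is modelled on the Poisson bracket of Feigin–Odesskii and Polishchuk on spaces of extensions over an elliptic curve. The map $\pi$ below corresponds to its Massey product description in [HP, Lemma 2.1]. We give a direct proof, valid also in characteristic two.

**Lemma 5.1.** *Let $\xi:0\to B\xrightarrow{i}C\xrightarrow{p}M\to0$ be an extension of bundles. Suppose that $\mathfrak m$ kills $V=\operatorname{Ext}^1_R(M,B)$, and that $iup=0$ in $\operatorname{Ext}^1_R(C,C)$ for all $u\in V$. Put*
$$L=\operatorname{End}(B)\,\xi+\xi\operatorname{End}(M)\subseteq V.$$
*Then $\dim_kV/L$ is even.*

*Proof.* Let
$$Z=\{\gamma\in\operatorname{Hom}(B,M):\gamma\xi=0,\ \xi\gamma=0\}.$$
By (3) and cyclicity of the trace, $Z$ is the orthogonal of $L$. Thus $\operatorname{Hom}(B,M)/Z$ embeds in $DL$. Its Matlis dual is the orthogonal $Z^\perp\subseteq\mathsf H(M,B)$, which contains $L$. Comparing lengths gives $Z^\perp=L$.

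*A surjection $\pi:Z\to V/L$.* Let $\gamma\in Z$. Since $\xi\gamma=0$, we can write $\gamma=pv$ with $v:B\to C$. Since $pv\xi=0$, we can write $v\xi=iu$ with $u\in V$. The choices change $u$ only by an element of $L$. So $\pi(\gamma)=u+L$ defines an $R$-linear map.

Conversely, let $u\in V$. As $iup=0$, we have $iu=v\xi$ for some $v:B\to C$. Then $pv\in Z$ and $\pi(pv)=u+L$. Hence $\pi$ is surjective.

*The identity $\langle\gamma,\pi\gamma\rangle=0$.* Keep $\gamma,v,u$ as above. Write $\equiv$ for congruence modulo the sum of the localizations at $x$ and at $y$.

Choose $s_x,s_y,\varepsilon$ for $\xi$. Let $r_x,r_y$ be the corresponding retractions onto $B$, so that $r_y-r_x=\varepsilon p$. Let $\eta\in\operatorname{Hom}(M,B)_{xy}$ represent $u$. Since $v\xi=iu$,
$$v\varepsilon-i\eta=w_x-w_y\tag{4}$$
for some $w_x\in\operatorname{Hom}(M,C)_x$ and $w_y\in\operatorname{Hom}(M,C)_y$.

Put $\alpha_x=pw_x$ and $\beta_x=r_xv$, and define $\alpha_y,\beta_y$ likewise. Then
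$$\gamma\varepsilon=\alpha_x-\alpha_y,\qquad\varepsilon\gamma=\beta_y-\beta_x.\tag{5}$$
Applying $r_x$ to (4) gives $\beta_x\varepsilon-\eta=r_xw_x-r_yw_y+\varepsilon\alpha_y$. Hence $\eta\equiv\beta_x\varepsilon-\varepsilon\alpha_y$, and (5) yields
$$\operatorname{tr}(\gamma\eta)\equiv\operatorname{tr}(\beta_x\beta_y)-\operatorname{tr}(\alpha_x\alpha_y).\tag{6}$$

For an endomorphism $\theta$ of a finitely generated projective module, put $\sigma(\theta)=\operatorname{tr}(\bigwedge^2\theta)$. Then $\sigma(\gamma\varepsilon)=\sigma(\varepsilon\gamma)$, and in general
$$\sigma(\theta-\theta')=\sigma(\theta)+\sigma(\theta')-\operatorname{tr}\theta\operatorname{tr}\theta'+\operatorname{tr}(\theta\theta').$$
Together with (5), this gives
$$\operatorname{tr}(\alpha_x\alpha_y)-\operatorname{tr}\alpha_x\operatorname{tr}\alpha_y\equiv\operatorname{tr}(\beta_x\beta_y)-\operatorname{tr}\beta_x\operatorname{tr}\beta_y.\tag{7}$$

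Taking traces in (5) shows that $\rho=\operatorname{tr}\alpha_x+\operatorname{tr}\beta_x=\operatorname{tr}\alpha_y+\operatorname{tr}\beta_y$ lies in $R_x\cap R_y$. Therefore
$$\operatorname{tr}\beta_x\operatorname{tr}\beta_y=(\rho-\operatorname{tr}\alpha_x)(\rho-\operatorname{tr}\alpha_y)\equiv\operatorname{tr}\alpha_x\operatorname{tr}\alpha_y.$$
By (6) and (7), $\operatorname{tr}(\gamma\eta)\equiv0$, as claimed.

*Conclusion.* The bilinear form $(\gamma,\gamma')\mapsto\langle\gamma',\pi\gamma\rangle$ on $Z$ is alternating. Its radical is $\ker\pi$, because $Z^\perp=L$. It therefore induces a nondegenerate alternating form on $Z/\ker\pi\cong V/L$, with values in $\operatorname{soc}I\cong k$. Such a space has even dimension. ∎

## 6. Dimension two

Assume that $d=2$ and that $R$ is not a hypersurface. Thus $\nu=\operatorname{edim}R\ge4$.

**Lemma 6.1.** *The algebra $\Lambda=\mathcal T(K,K)$ equals $k\oplus\mathfrak r$, where $\mathfrak r^2=0$ and $\dim_k\mathfrak r=\nu$.*

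*Proof.* Completion does not change $\Lambda$, so assume that $R$ is complete.

*Step 1: Auslander's fundamental module* (compare [Au]). Take a generator
$$0\to R\to E\xrightarrow{q}\mathfrak m\to0$$
of $\operatorname{Ext}^1_R(\mathfrak m,R)\cong k$, and let $s\in E$ be the image of $1$. The long exact sequence gives $\operatorname{Ext}^{>0}_R(E,R)=0$. So $E$ is a bundle of rank two representing $K[-1]$, and $\Lambda=\mathcal T(E,E)$.

The sequence trivializes $\bigwedge^2E$ on $U$. This gives an alternating form $[\ ,\ ]:E\times E\to R$ with $[s,t]=q(t)$. For $t,t',t''\in E$ and $\theta\in\operatorname{End}(E)$, the rank two identities
$$[t,t']t''+[t',t'']t+[t'',t]t'=0,\tag{8}$$
$$[\theta t,t']+[t,\theta t']=(\operatorname{tr}\theta)[t,t']\tag{9}$$
hold on $U$, hence on $E$.

The module $E$ has no nonzero free summand. Indeed, if $E=R\oplus E'$, then $E'|_U\cong\bigwedge^2E|_U$ is trivial. Then $E$ is free, and $R$ is regular. In particular, every linear form on $E$ takes values in $\mathfrak m$, so $[E,E]\subseteq\mathfrak m$.

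Nor has $E$ a nonzero cyclic summand. The scheme $U$ is connected, since $\Gamma(U,\mathcal O_U)=R$ is local. Such a summand would therefore have positive rank throughout $U$, and so be faithful and free.

*Step 2: evaluation at $s$.* By Step 1, $\Lambda$ acts on $E/\mathfrak mE$. We claim that the left $\Lambda$-linear map
$$\mathrm{ev}:\Lambda\to E/\mathfrak mE,\qquad\theta\mapsto\theta s,$$
is bijective.

Suppose $\theta s\in\mathfrak mE$, and write $\theta s=\sum q(t_j')t_j$. Then $\theta-\sum[-,t_j']t_j$ kills $s$, so it factors through $q$. The resulting map $\mathfrak m\to E$ extends to $R$, because $\operatorname{Ext}^1_R(k,E)=0$. Thus $\theta$ factors through a free module, and $\mathrm{ev}$ is injective.

By (1) and (F1), $\dim\Lambda=b_0=b_1=\dim\underline{\operatorname{Hom}}(E,k)=\mu(E)$. This proves the claim. Consequently
$$\ell:\Lambda\to\mathfrak m/\mathfrak m^2,\qquad\theta\mapsto q(\theta s),$$
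is surjective with kernel $k\cdot1$, and $\dim\Lambda=\nu+1$.

*Step 3: products.* We claim that
$$[t,t']\in(q(t),q(t'))+\mathfrak m^2\qquad(t,t'\in E).\tag{10}$$
The claim is unaffected by changing $t,t'$ by elements of $\mathfrak mE$. Since $q(\mathfrak mE)=\mathfrak m^2$, prime avoidance for cosets allows us to assume that $q(t),q(t')$ is a system of parameters.

Applying $q$ to (8) shows that $[t,t']$ maps into the socle of $\bar R=R/(q(t),q(t'))$. This artinian Gorenstein ring has embedding dimension at least $\nu-2\ge2$. The square of its maximal ideal is therefore nonzero, and so contains the socle. This proves (10).

By (9),
$$q(\theta\theta's)=(\operatorname{tr}\theta)\,q(\theta's)-[\theta s,\theta's].$$
By (10), $\ell(\theta\theta')$ lies in the span of $\ell(\theta)$ and $\ell(\theta')$. Hence
$$\theta\theta'\in k+k\theta+k\theta'\qquad(\theta,\theta'\in\Lambda).\tag{11}$$

*Step 4: the algebra structure.* Let $\theta$ be non-scalar. By (11), $\Lambda_\theta=k+k\theta$ is a subalgebra, and left multiplication by $\theta$ preserves every line of $\Lambda/\Lambda_\theta\ne0$. So $\Lambda_\theta$ acts on this quotient through an algebra map $\Lambda_\theta\to k$. Its kernel is spanned either by an idempotent or by an element of square zero.

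Suppose it is spanned by an idempotent $j$. Then $j\Lambda\subseteq\Lambda_\theta$, so $j\Lambda=j\Lambda_\theta=kj$. By Step 2, $j$ has rank one on $E/\mathfrak mE$. As $R$ is complete, $j$ lifts to an idempotent of $\operatorname{End}(E)$. Its image is a nonzero cyclic summand, contrary to Step 1.

Thus every element of $\Lambda$ is a scalar plus an element of square zero. It follows that $\Lambda=k\oplus\mathfrak r$ is local, and that every element of its radical $\mathfrak r$ has square zero.

For $\theta,\theta'\in\mathfrak r$, (11) gives $\theta\theta'=a\theta+a'\theta'$ with $a,a'\in k$. Multiplying on the left by $\theta$ gives $a'\theta\theta'=0$. Multiplying on the right by $\theta'$ gives $a\theta\theta'=0$. Whether or not $a=a'=0$, we obtain $\theta\theta'=0$. ∎

**Proposition 6.2.** *The space $V=\mathcal T(K^2[-1],K^2)=\operatorname{Ext}^1_R(K^2,K^2)$ is mobile.*

*Proof.* By (F2), $\operatorname{Ext}^1_R(K,K)\cong D\Lambda$ as a $\Lambda$-bimodule. Choose a basis $1,\theta_1,\dots,\theta_\nu$ of $\Lambda$ with $\theta_i\in\mathfrak r$, and let $\eta_0,\eta_1,\dots,\eta_\nu$ be the dual basis. By Lemma 6.1,
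$$\theta_i\eta_j=\eta_j\theta_i=\delta_{ij}\eta_0\qquad(i\ge1,\ j\ge0).$$

Write $\xi\in V$ as $\sum_{j=0}^\nu X_j\eta_j$ with $X_j\in M_2(k)$. Consider those $\xi$ for which $X_1$ is invertible and only scalar matrices commute with both $X_1^{-1}X_2$ and $X_1^{-1}X_3$. They form an open set. It is nonempty: take $X_1$ to be the identity and $X_2,X_3$ the two off-diagonal matrix units.

For such a $\xi$, let $L=M_2(\Lambda)\xi+\xi M_2(\Lambda)$. Since $(Y\theta_1)\xi=YX_1\eta_0$ for $Y\in M_2(k)$, the space $L$ contains $M_2(k)\eta_0$. Therefore $V/L$ is the cokernel of
$$M_2(k)^2\to M_2(k)^\nu,\qquad(Y,Y')\mapsto(YX_j+X_jY')_{1\le j\le\nu}.$$
A pair in the kernel has $Y=-X_1Y'X_1^{-1}$, with $Y'$ commuting with every $X_1^{-1}X_j$. So the kernel is one-dimensional, and
$$\dim_kV/L=4\nu-7.$$

This number is odd. By Lemma 5.1, there is $u\in V$ with $iup\ne0$, where $i,p$ are the maps of the extension $\xi$. Up to shift and sign, $iup$ is $\kappa_\xi(u)$. Thus $\kappa_\xi|_V\ne0$ on a nonempty open subset of $V$. ∎

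**Proof of Theorem A.** A mobile subspace exists by Proposition 6.2 if $d=2$, and by Proposition 4.2 or 4.3 if $d\ne2$. Apply Proposition 3.2. ∎

## References

- [Au] M. Auslander, *Rational singularities and almost split sequences*, Trans. Amer. Math. Soc. 293 (1986).
- [Av] L. L. Avramov, *Infinite free resolutions*, in: Six Lectures on Commutative Algebra, Birkhäuser, 1998.
- [AI] L. L. Avramov and S. B. Iyengar, *Constructing modules with prescribed cohomological support*, Illinois J. Math. 51 (2007).
- [Bu] R.-O. Buchweitz, *Maximal Cohen–Macaulay Modules and Tate Cohomology*, Math. Surveys Monogr. 262, AMS, 2021.
- [BGS] R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer, *Cohen–Macaulay modules on hypersurface singularities II*, Invent. Math. 88 (1987).
- [D] E. Dieterich, *Reduction of isolated singularities*, Comment. Math. Helv. 62 (1987).
- [FP] D. Faenzi and J. Pons-Llopis, *The Cohen–Macaulay representation type of arithmetically Cohen–Macaulay varieties*, arXiv:1504.03819.
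- [G] T. H. Gulliksen, *On the deviations of a local ring*, Math. Scand. 47 (1980).
- [H] J. Herzog, *Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen–Macaulay-Moduln*, Math. Ann. 233 (1978).
- [HY] N. Hiramatsu and Y. Yoshino, *Krull–Gabriel dimension and Cohen–Macaulay representations*, arXiv:2608.04491.
- [HP] Z. Hua and A. Polishchuk, *Elliptic bihamiltonian structures from relative shifted Poisson structures*, arXiv:2007.12351.
- [HL] C. Huneke and G. J. Leuschke, *Local rings of countable Cohen–Macaulay type*, Proc. Amer. Math. Soc. 131 (2003).
- [KLT] T. Kobayashi, J. Lyle and R. Takahashi, *Maximal Cohen–Macaulay modules that are not locally free on the punctured spectrum*, J. Pure Appl. Algebra 224 (2020); arXiv:1903.03287.
- [LW] G. J. Leuschke and R. Wiegand, *Brauer–Thrall theory for maximal Cohen–Macaulay modules*, arXiv:1211.3172.
- [PR] D. Popescu and M. Roczen, *The second Brauer–Thrall conjecture for isolated singularities of excellent hypersurfaces*, Manuscripta Math. 71 (1991).
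- [P] G. Puninski, *The Ziegler spectrum and Ringel's quilt of the A-infinity plane singularity*, arXiv preprint, 2016.
- [Sj] G. Sjödin, *A set of generators for $\operatorname{Ext}_R(k,k)$*, Math. Scand. 38 (1976).
- [St] B. Stone, *Super-stretched and graded countable Cohen–Macaulay type*, arXiv:1301.3593.
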